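\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Approximately local derivations and perturbations]{Approximately local derivations and perturbations of C$^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle the question of whether the derivations of a C$^*$-algebra always form a hyperreflexive space. On a unital simple C$^*$-algebra or a von Neumann algebra, the distance from a linear map to the derivations is controlled, with an absolute constant, by tests involving one element and one pure state. In general the answer is negative: hyperreflexivity fails for a separable exact C$^*$-algebra. We further show that this algebra is a limit, in the Kadison--Kastler and completely bounded Banach--Mazur distances, of separable exact C$^*$-algebras which are not isomorphic to it.
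\end{abstract}

\maketitle

\section{Introduction and preliminaries}

Let $A$ be a C$^*$-algebra, and let $\Der(A)$ stand for the space of its derivations, that is, of the linear maps $D:A\to A$ obeying the rule $D(ab)=D(a)b+aD(b)$. There are two natural measures of how far a linear map $T:A\to A$ is from being a derivation. One is its distance to $\Der(A)$ in the operator norm. The other lets the derivation vary from point to point:
$$\alpha(T):=\sup_{\|a\|\le 1}\ \inf_{D\in\Der(A)}\|T(a)-D(a)\|.$$
The space $\Der(A)$ is \emph{reflexive} if it contains every bounded $T$ with $\alpha(T)=0$. It is \emph{hyperreflexive} if there is a constant $K$ such that
$$\dist(T,\Der(A))\le K\,\alpha(T)$$
for every bounded $T$. Such inequalities go back to W. Arveson's distance formula \cite{Arv}, and the reflexivity of spaces of derivations was proposed for study by D.R. Larson \cite{Lar}. The following facts are known.
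\begin{enumerate}[$\checkmark$]
\item $\Der(A)$ is always reflexive (V. Shul'man, 1994 \cite{Shu}; see also R.V. Kadison, 1990 \cite{Kad90} and B.E. Johnson, 2001 \cite{John01}).
\item A linear map $T$ is a derivation as soon as, for each $a$ and each state $\phi$, some derivation $D$ satisfies $\phi T(a)=\phi D(a)$ (A. Ben Ali Essaleh, A.M. Peralta, M.I. Ram\'{\i}rez, 2014 \cite{EPR}). A non-linear counterpart appears in \cite{Loc}.
\item $\Der(A)$ is hyperreflexive when the bounded Hochschild cohomology group $H^2(A,A)$ vanishes (V. Shul'man, 1994 \cite{Shu}).
\item Hyperreflexivity holds for certain group algebras (J. Alaminos, J. Extremera, A.R. Villena, 2010 \cite{AEV}), and for spaces of cocycles on C$^*$-algebras whenever the next cohomology group is Hausdorff (E. Samei, J. Soltani Farsani, 2014 \cite{SS}).
\end{enumerate}

These results leave open whether $\Der(A)$ is hyperreflexive for every C$^*$-algebra $A$. This problem is different from the hyperreflexivity of von Neumann algebras as subspaces of $B(H)$, recently announced in \cite{OAI}.\smallskip

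Our starting point is the idea of \cite{EPR}. There one evaluates $T(a)$ at those states which annihilate $D(a)$ for every derivation $D$. This gives continuity through dissipativity, and then determines the corners of $T^{**}$ at projections of the bidual. We turn this test into a seminorm. Recall that a state $\phi$ is \emph{definite} at a self-adjoint element $a$ if $\phi(a^2)=\phi(a)^2$, that is, if its GNS vector is an eigenvector for $a$.

\begin{definition}
For a linear map $T:A\to A$, let $\beta(T)\in[0,\infty]$ be the supremum of $|\phi T(a)|$ over all self-adjoint contractions $a\in A$ and all pure states $\phi$ which are definite at $a$.
\end{definition}

We write $\ad d=[d,\cdot\,]$. We shall use the Kadison--Sakai theorem in the following form \cite[4.1.6 and 4.1.7]{Sak}: \emph{if $A$ acts non-degenerately on a Hilbert space, every $D\in\Der(A)$ equals $\ad d$ for some $d\in A''$ with $\|d\|\le\|D\|$.} In particular $\phi D(a)=0$ when $\phi$ is definite at $a$, and so
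$$\beta(T)\le\alpha(T)\le\dist(T,\Der(A)).$$

In Section \ref{s2} we prove that a linear map with $\beta(T)<\infty$ is continuous, and is close to a commutator in each irreducible representation. In Section \ref{s3} we deduce that $\dist(T,\Der(A))\le 6600\,\beta(T)$ if $A$ is unital and simple, or a von Neumann algebra (Theorem \ref{t main}). For arbitrary $A$, a similar estimate holds for derivations with values in $A^{**}$ (Corollary \ref{c bidual}). For von Neumann algebras, the hypothesis of Shul'man's criterion is the degree two case of the Kadison--Ringrose problem. Our proof uses no cohomological hypothesis.\smallskip

Section \ref{s4} gives the negative answer for general C$^*$-algebras (Theorem \ref{t counter}). Here a second ingredient is needed, namely the deformation of the regular representation of a free group due to T. Pytlik and R. Szwarc \cite{PS}.\smallskip

The same example bears on an older problem. R.V. Kadison and D. Kastler \cite{KK} measured the distance $d(A,B)$ between two algebras on a Hilbert space by the Hausdorff distance between their unit balls, and asked whether sufficiently close algebras are isomorphic. M.D. Choi and E. Christensen found non-separable counterexamples \cite{CC}. E. Christensen, A. Sinclair, R. Smith, S. White and W. Winter gave a positive answer for separable nuclear C$^*$-algebras \cite{CSSWW}, and \'E. Ricard and J. Roydor obtained the analogue for the completely bounded Banach--Mazur distance \cite{RR}. In Section \ref{s5} we show that both theorems fail for separable exact C$^*$-algebras (Theorem \ref{t KK}). We exclude abstract isomorphism, which is more than excluding unitary conjugacy, and we know of no earlier separable example of this kind.\smallskip

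A linear map is \emph{symmetric} if it equals $T^\sharp:a\mapsto T(a^*)^*$. Since $\beta(T^\sharp)=\beta(T)$, every $T$ can be written as
\begin{equation}\label{e split}
T=T_1+iT_2,\quad\text{with $T_j$ symmetric and }\beta(T_j)\le\beta(T).
\end{equation}

\section{Automatic continuity and irreducible representations}\label{s2}

The first result is a quantitative form of the dissipativity argument of A. Kishimoto \cite{Kis}, as used in \cite[Theorem 2.1]{EPR}.

\begin{proposition}\label{p cont}
Every linear map $T$ on a C$^*$-algebra with $\beta(T)<\infty$ is continuous.
\end{proposition}

\begin{proof}
By \eqref{e split} we may take $T$ symmetric. Given $0\ne a=a^*$, choose a pure state $\phi$ with $|\phi(a)|=\|a\|$. It is definite at $a$, so
$$\|a-sT(a)\|\ge(1-s\beta(T))\|a\|\qquad(s>0).$$
Suppose that $a_n=a_n^*\to0$ and $T(a_n)\to b$. Applying the inequality to $a_n+sb$ and passing to the limit gives $s^2\|T(b)\|\ge(1-s\beta(T))s\|b\|$. Dividing by $s$ and letting $s\to0$, we get $b=0$. The closed graph theorem finishes the proof.
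\end{proof}

\begin{theorem}\label{t irred}
Let $T:A\to A$ be a symmetric linear map with $\beta:=\beta(T)<\infty$, and let $\pi:A\to B(H)$ be an irreducible representation. There exists $h=h^*\in B(H)$ with $\|h\|\le\|T\|$ and
$$\|\pi T(a)-i[h,\pi(a)]\|\le300\,\beta\,\|a\|\qquad(a\in A).$$
\end{theorem}

Before the proof we transfer the test to the bidual. Extend $\pi$ normally to $A^{**}$ and put $S=\pi\circ T^{**}$. This map is symmetric and weak$^*$-continuous.

\begin{lemma}\label{l bidual}
Let $\xi\in H$ be a unit vector.
\begin{enumerate}[$(a)$]
\item If $x=x^*\in A^{**}$ and $\pi(x)\xi=0$, then $|\langle S(x)\xi,\xi\rangle|\le\beta\|x\|$.
\item If $p\in A^{**}$ is a projection and $\pi(p)\xi=\xi$, then $|\langle S(p)\xi,\xi\rangle|\le2\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e\in A^{**}$ be the support of the pure state $\phi=\langle\pi(\cdot)\xi,\xi\rangle$. The support of a pure state is a closed projection (cf. \cite[3.13.6]{Ped}). That is, the C$^*$-algebra $A\cap(1-e)A^{**}(1-e)$ is weak$^*$-dense in $(1-e)A^{**}(1-e)$. The state $\phi$ is definite at the self-adjoint elements of the former algebra, and $x$ lies in the latter. Thus $(a)$ follows from Kaplansky's density theorem.

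For $(b)$, Kadison's transitivity theorem provides a positive contraction $a\in A$ with $\pi(a)\xi=\xi$. Then $|\phi T(a)|\le\beta$, and $(a)$ applies to the contraction $p-a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t irred}]
Let $z\in A^{**}$ be the central cover of $\pi$, and identify $zA^{**}$ with $B(H)$. For a projection $p\in B(H)$ the operator $S(p)$ is self-adjoint, so Lemma \ref{l bidual} gives
\begin{equation}\label{e corners}
\|pS(p)p\|\le2\beta,\qquad\|p^\perp S(p)p^\perp\|\le\beta.
\end{equation}
Consider the symmetric bilinear map on $B(H)$ given by
$$J(x,y)=S(xy+yx)-S(x)y-yS(x)-xS(y)-S(y)x.$$
Since $J(p,p)=2\big(p^\perp S(p)p^\perp-pS(p)p\big)$, we have $\|J(p,p)\|\le4\beta$. If $p\le q$ are projections, expanding $J(q-p,q-p)$ yields $\|J(p,q)\|\le6\beta$. A positive contraction $x$ of finite rank is a convex combination of a chain of projections, whence $\|J(x,x)\|\le6\beta$. For two such contractions, expanding $J(x+y,x+y)$ gives $\|J(x,y)\|\le18\beta$. Decomposing into positive parts, we obtain
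\begin{equation}\label{e J}
\|J(x,y)\|\le144\,\beta\|x\|\|y\|\quad\text{for $x=x^*$ and $y$ of finite rank.}
\end{equation}

We now average, following Johnson's treatment of Jordan derivations \cite{John96}. Let $f\neq0$ be a finite rank projection and $F=fB(H)f$. Let $\tr$ be the normalized trace of $F$, and $du$ the Haar probability measure on its unitary group. Put $S_f(x)=fS(x)f$ and $d_f=\int S_f(u)u^*\,du$. For $x\in F$,
$$\int S_f(xu)u^*\,du=d_fx,\qquad\int S_f(ux)u^*\,du=\int S_f(u)xu^*\,du.$$
Indeed, these follow from invariance when $x$ is unitary, and by linearity in general. Therefore
$$\int fJ(x,u)u^*\,du=[d_f,x]-S_f(x)-\tr(S_f(x))f.$$
By \eqref{e corners}, $|\tr S_f(p)|\le2\beta$ for each projection $p\in F$, so $|\tr S_f(x)|\le4\beta\|x\|$ for $x=x^*\in F$. Together with \eqref{e J}, this gives $\|S_f(x)-[d_f,x]\|\le148\beta\|x\|$.

Let $d$ be a weak$^*$ cluster point of $(d_f)$ as $f$ increases to $1$, so that $\|d\|\le\|T\|$. Then $\|S(x)-[d,x]\|\le148\beta\|x\|$ for self-adjoint $x$ of finite rank, and by weak$^*$-continuity for all self-adjoint $x\in B(H)$. Taking self-adjoint parts, we may replace $d$ by $ih=\frac12(d-d^*)$.

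Finally, if $a=a^*\in A$, Lemma \ref{l bidual}$(a)$ shows that $\|S((1-z)a)\|\le\beta\|a\|$. Hence $\|\pi T(a)-i[h,\pi(a)]\|\le149\beta\|a\|$. For general $a$ the constant is at most doubled.
\end{proof}

\section{Hyperreflexivity of the space of derivations}\label{s3}

The goal of this section is the following distance estimate.

\begin{theorem}\label{t main}
Let $A$ be a unital simple C$^*$-algebra or a von Neumann algebra. Every linear map $T:A\to A$ satisfies
$$\dist(T,\Der(A))\le6600\,\beta(T).$$
In particular, $\Der(A)$ is hyperreflexive.
\end{theorem}

We must bring the operators of Theorem \ref{t irred} back into $A$. The next lemma shows that it is enough to do so on small corners, because the errors made on orthogonal corners do not add up.

\begin{lemma}\label{l patch}
Let $P\subseteq Q$ be von Neumann algebras with the same unit, and let $k\in Q$ and $\eps,\eta>0$. Assume that
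\begin{enumerate}[$(a)$]
\item $\dist([k,x],P)\le\eps\|x\|$ for every $x\in P$;
\item every non-zero central projection of $P$ majorizes a non-zero projection $p\in P$ with $\dist(pkp,\mathbb Cp)\le\eta$.
\end{enumerate}
Then $\dist(k,P)\le\eta+2\eps$.
\end{lemma}

\begin{proof}
By weak$^*$ compactness, distances to $P$ are attained, and the convex set $\{y\in Q:\dist(y,P)\le\eps\}$ is weak$^*$-closed.

Given a non-zero projection $q\in P$, apply $(b)$ to its central support. The resulting $p$ satisfies $pPq\ne0$, so some non-zero partial isometry $v\in P$ has $v^*v\le q$ and $vv^*\le p$. By Zorn's lemma, $1=\sum_jq_j$ for mutually orthogonal projections $q_j=v_j^*v_j$, where each $v_jv_j^*$ lies under a projection as in $(b)$. The identity
$$q_jkq_j=v_j^*kv_j-v_j^*[k,v_j]q_j$$
provides $m_j\in q_jPq_j$ with $\|q_jkq_j-m_j\|\le\eta+\eps$. Thus $k'=\sum_jq_jkq_j$ is within $\eta+\eps$ of $\sum_jm_j\in P$.

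Averaging over signs shows that $k'$ lies in the weak$^*$-closed convex hull of the elements $uku$ with $u=\sum_j\pm q_j$. Since $k-uku=[k,u]u$ is within $\eps$ of $P$, so is $k-k'$.
\end{proof}

Let $T$ be a symmetric map on a C$^*$-algebra $A$, and let $300\beta(T)<\eps<\infty$. Regard $A$ as a subalgebra of $N=\prod_\pi B(H_\pi)$, where $\pi$ runs through representatives of its irreducible representations. Apply Theorem \ref{t irred} to each $\pi$ and subtract a scalar. We obtain a positive element $h=(h_\pi)\in N$ such that
\begin{equation}\label{e h}
\min\sigma(h_\pi)=0\ \text{ for all }\pi,\qquad\|T(x)-i[h,x]\|\le\eps\|x\|\quad(x\in A).
\end{equation}
Observe that central projections of $A$ are central in $N$.

\begin{lemma}\label{l top}
Suppose that $A$ is unital. Let $c\in A$ be a non-zero central projection and $L=\|ch\|$. There is a self-adjoint $a\in cA$ such that $a\le c(h+\eps)$ and the spectrum of $a$ in $cA$ meets $(L-2\eps,\infty)$.
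\end{lemma}

\begin{proof}
Choose $\pi$ with $\pi(c)=1$ and unit vectors $\xi,\zeta\in H_\pi$ with $\langle h_\pi\xi,\xi\rangle>L-\eps/2$ and $\langle h_\pi\zeta,\zeta\rangle<\eps/2$. By Kadison's transitivity theorem, $\pi(u)\xi=\zeta$ for a unitary $u\in A$. Let $a$ be the self-adjoint part of $icu^*T(u)$. By \eqref{e h}, $\|a-c(h-u^*hu)\|\le\eps$. Hence $a\le c(h+\eps)$ and $\langle\pi(a)\xi,\xi\rangle>L-2\eps$.
\end{proof}

Consequently, every projection $p\le c$ in $N^{**}$ with $pap\ge(L-2\eps)p$ satisfies
\begin{equation}\label{e flat}
(L-3\eps)p\le php\le Lp.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t main}]
By \eqref{e split}, it suffices to show that $\dist(T,\Der(A))\le11\eps$ for $T$ and $\eps$ as in \eqref{e h}. We view $A^{**}$ as a von Neumann subalgebra of $N^{**}$.\smallskip

Assume first that $A$ is unital and simple. We apply Lemma \ref{l patch} with $P=A^{**}$, $Q=N^{**}$, $k=h$ and $\eta=3\eps$. Condition $(a)$ follows by taking the second adjoint of $T-i\ad h:A\to N$. To check $(b)$, take $a$ from Lemma \ref{l top} with $c=1$, and let $p_0\in A^{**}$ be the range projection of $(a-L+2\eps)^+\ne0$. If $c'\in A^{**}$ is a non-zero central projection, then $x\mapsto c'x$ is injective on $A$ by simplicity. So $p=c'p_0$ is non-zero, and it satisfies \eqref{e flat}.

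Thus $\dist(h,A^{**})\le5\eps$. Since $h\in N$, the Hahn--Banach theorem gives $\dist(h,A)=\dist(h,A^{**})$. Now \eqref{e h} yields $\dist(T,\Der(A))\le11\eps$.\smallskip

Assume next that $A$ is a von Neumann algebra. There is a central projection $z\in A^{**}$ such that $x\mapsto xz$ is a $^*$-isomorphism of $A$ onto $P=zA^{**}$. Put $Q=zN^{**}z$ and $k=zhz$. Compressing \eqref{e h}, we get
$$\|T(x)z-i[k,xz]\|\le\eps\|x\|\qquad(x\in A),$$
which gives $(a)$. For a non-zero central projection $c\in A$, take $a$ from Lemma \ref{l top}, and let $p\in cA$ be its spectral projection for $(L-2\eps,\infty)$. By \eqref{e flat}, the non-zero projection $pz$ verifies $(b)$ with $\eta=3\eps$. Hence $\|k-mz\|\le5\eps$ for some $m\in A$. Since $x\mapsto xz$ is isometric, $\|T-i\ad m\|\le11\eps$.
\end{proof}

For bounded $T$, let $\partial T(x,y)=T(xy)-T(x)y-xT(y)$. If $A$ is unital, then
\begin{equation}\label{e cob}
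\beta(T)\le3\|\partial T\|.
\end{equation}
Indeed, $\|T(1)\|\le\|\partial T\|$. If $\phi$ is definite at a self-adjoint contraction $a$, write $a-\phi(a)1=xy$, where $x,y$ are real continuous functions of $a$ vanishing at $\phi(a)$ and $\|x\|\|y\|\le2$. Then $\phi(T(x)y)=\phi(xT(y))=0$, and \eqref{e cob} follows. In particular, $\partial$ has closed range for the algebras in Theorem \ref{t main}. So $H^2(A,A)$ is Hausdorff for every unital simple C$^*$-algebra.

\begin{corollary}\label{c bidual}
Let $T$ be a linear map on an arbitrary C$^*$-algebra $A$. Regarding $T$ as a map into $A^{**}$, we have
$$\inf_{d\in A^{**}}\|T-(\ad d)|_A\|\le2\cdot10^7\,\beta(T).$$
\end{corollary}

\begin{proof}
Let $T$ be symmetric with $\beta(T)<\infty$. By \eqref{e h}, $\|\partial T\|\le900\beta(T)$. Separate weak$^*$-continuity gives $\|\partial(T^{**})\|=\|\partial T\|$, so $\beta(T^{**})\le2700\beta(T)$ by \eqref{e cob}. The proof of Theorem \ref{t main} shows that $\dist(T^{**},\Der(A^{**}))\le3300\cdot2700\,\beta(T)$, and the derivations of $A^{**}$ are inner. Now use \eqref{e split}.
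\end{proof}

\section{A space of derivations which is not hyperreflexive}\label{s4}

In general, the derivations in Corollary \ref{c bidual} cannot be chosen with values in $A$.

\begin{theorem}\label{t counter}
There exist a separable unital exact C$^*$-algebra $E_0$ and bounded linear maps $T_n:E_0\to E_0$ such that
$$\alpha(T_n)\le4\quad\text{and}\quad\dist(T_n,\Der(E_0))\ge\tfrac14\sqrt{2n}\qquad(n\in\mathbb N).$$
\end{theorem}

We construct $E_0$ as a member of a family $(E_t)$, which will be used again in Section \ref{s5}. The use of convergent sequences has a precedent in Johnson's perturbation example \cite{John82}.\smallskip

Let $G$ be the free group on generators $s_1,s_2,\dots$, with unit $e$. Let $\lambda$ and $r$ be its left and right regular representations on $H=\ell^2(G)$, and let $R=C^*(\lambda(G))$. The Cayley tree of $G$ has an edge labelled $j$ between $g$ and $gs_j$. The following representations are those of Pytlik and Szwarc \cite{PS}, in the cocycle form of A. Valette \cite{Val}. Their use as uniformly small deformations appears in \cite{BOT}.

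\begin{lemma}\label{l PS}
For $0\le t\le\frac12$ there is a unitary representation $\pi_t$ of $G$ on $H$ such that, for all $g$ and $j$, the operator $\pi_t(g)-\lambda(g)$ has finite rank and norm at most $4t$, and $\langle\pi_t(s_j)\delta_e,\delta_e\rangle=t$.
\end{lemma}

\begin{proof}
Put $\kappa=\sqrt{1-t^2}$. For adjacent vertices $v,w$, let $U(v,w)$ be the unitary given by
$$\delta_v\mapsto\kappa\delta_v-t\delta_w,\qquad\delta_w\mapsto t\delta_v+\kappa\delta_w,$$
which fixes the other basis vectors. Then $U(w,v)=U(v,w)^{-1}$ and $\lambda(g)U(v,w)\lambda(g)^*=U(gv,gw)$. If $e=v_0,\dots,v_m=g$ is the geodesic from $e$ to $g$, set
$$V=U(v_0,v_1)\cdots U(v_{m-1},v_m),\qquad\pi_t(g)=V\lambda(g).$$
Backtracking cancels in such products, so $\pi_t$ is a representation. Clearly $\langle\pi_t(s_j)\delta_e,\delta_e\rangle=t$.

For $g\neq e$, the operator $V$ fixes the basis vectors off the geodesic. On $\delta_{v_0},\dots,\delta_{v_m}$ its matrix satisfies $V_{ij}=0$ for $i>j+1$, $V_{j+1,j}=-t$, $V_{jj}\in\{\kappa,\kappa^2\}$, and $0\le V_{ij}\le t^{j-i}$ for $i<j$. Summing over the diagonals, we find $\|V-1\|\le t+t^2+t/(1-t)\le4t$.
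\end{proof}

Define unitaries $W_t$ on $H\otimes H$ by $W_t(\delta_g\otimes\xi)=\delta_g\otimes\pi_t(g)\xi$. As in Fell's absorption principle, $\rho_t(a)=W_t(a\otimes1)W_t^*$ is a faithful representation of $R$ with $\rho_t(\lambda(g))=\lambda(g)\otimes\pi_t(g)$. Since $\|W_t-W_0\|\le4t$,
\begin{equation}\label{e close}
\|\rho_t-\rho_0\|_{cb}\le8t.
\end{equation}

The group $G$ is exact, so its action on $\ell^\infty(G)$ by left translations is amenable \cite[\S5.1]{BO}. Amenability is witnessed by countably many functions. Hence there is a separable, unital, invariant C$^*$-subalgebra $\mathcal D\subseteq\ell^\infty(G)$, containing $c_0(G)$, on which $G$ acts amenably. The full crossed product $\mathcal D\rtimes G$ is then nuclear \cite[Theorem 4.3.4]{BO}, and so are its quotients
$$\mathcal C=C^*(\mathcal D,\lambda(G))\quad\text{and}\quad\mathcal N=C^*(1\otimes\mathcal D,\rho_0(R)).$$
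Note that $\mathcal C$ contains the compact operators $K(H)$. Put
$$\mathcal B=R\otimes_{\min}\mathcal C,\qquad A_t=\rho_t(R).$$
Then $A_0\subseteq\mathcal N\subseteq\mathcal B$, and $A_t\subseteq\mathcal B$ by Lemma \ref{l PS}. The algebra $\mathcal B$ is separable and exact. Its weak closure $\mathcal M=R''\,\overline\otimes\,B(H)$ is a factor, so $\mathcal B$ is prime and has trivial centre. Finally, let
$$E_t=\Big\{b=(b_k)_{k\in\mathbb N}\subseteq\mathcal B:\ b_\infty:=\lim_kb_k\text{ exists in norm and lies in }A_t\Big\}.$$
This is a unital C$^*$-subalgebra of $C(\mathbb N\cup\{\infty\})\otimes\mathcal B$, and is therefore separable and exact.

\begin{proof}[Proof of Theorem \ref{t counter}]
Fix $n$. We use a truncation of the operator behind the standard non-unitarizable representation of $G$ (see \cite{PS} and \cite[Chapter 2]{Pis}). Let $y\delta_v=\delta_w$ if the geodesic from $v$ to $e$ starts with an edge $\{v,w\}$ of label at most $n$, and let $y\delta_v=0$ otherwise. Being a sum of $2n$ partial isometries, $y$ is bounded. Moreover,
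\begin{equation}\label{e y}
y\delta_e=0,\qquad\|y^*\delta_e\|=\sqrt{2n}.
\end{equation}
The operator $\lambda(g)y\lambda(g)^*$ is given by the same rule, with $g$ in place of $e$. The two operators agree off the geodesic from $e$ to $g$, and both are contractive on the span of its vertices. Their difference therefore has finite rank and norm at most $2$.

Put $x=1\otimes y\in\mathcal M$. Then $\|x-W_0xW_0^*\|\le2$, and $W_0xW_0^*$ commutes with $A_0$. Hence
\begin{equation}\label{e x}
\|[x,a]\|\le4\|a\|\qquad(a\in A_0).
\end{equation}
Let $(f_k)$ be an approximate unit of $K(H)$ which is quasi-central for $R$ \cite[3.12.14]{Ped}, and set $x_k=1\otimes yf_k\in\mathcal B$. Since $[y,\lambda(g)]$ is compact, $[yf_k,\lambda(g)]\to[y,\lambda(g)]$ in norm. It follows that $[x_k,a]\to[x,a]$ in norm for each $a\in A_0$, and in particular $[x,a]\in\mathcal B$. Define
$$T_n(b)_k=[x_k,b_k]-[x,b_\infty]\qquad(b\in E_0).$$
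This sequence tends to $0$, so $T_n$ is a bounded linear map on $E_0$.\smallskip

Given a contraction $b\in E_0$, choose $m$ with $\|T_n(b)_k\|\le4$ for $k>m$. Let $D$ be the inner derivation given by $(x_1,\dots,x_m,0,0,\dots)$. By \eqref{e x}, $\|T_n(b)-D(b)\|\le4$. Thus $\alpha(T_n)\le4$.\smallskip

Now let $D\in\Der(E_0)$ be arbitrary and $K=\|T_n-D\|$. Derivations vanish on central projections, so $D(b)_k=D_k(b_k)$ for some $D_k\in\Der(\mathcal B)$. Testing on sequences supported at $k$ gives $\|D_k-\ad x_k\|\le K$. Testing on constant sequences shows that $D_\infty(a)=\lim_kD_k(a)$ defines a derivation of $A_0$ with $\|D_\infty\|\le K$. By the Kadison--Sakai theorem,
$$D_k=\ad(x_k+w_k),\qquad D_\infty=\ad w_\infty,$$
with $w_k,w_\infty\in\mathcal M$ of norm at most $K$. If $w$ is a weak$^*$ cluster point of $(w_k)$, then $x+w-w_\infty$ commutes with every $\lambda(g)\otimes\lambda(g)$.

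Let $\tau$ be the canonical trace of $R''$. The slice map $\tau\otimes\mathrm{id}:\mathcal M\to B(H)$ intertwines conjugation by $\lambda(g)\otimes\lambda(g)$ with conjugation by $\lambda(g)$. So $y'=(\tau\otimes\mathrm{id})(x+w-w_\infty)$ lies in $\lambda(G)'$, and $\|y'-y\|\le2K$. As $\delta_e$ is a trace vector for $\lambda(G)'$, we deduce from \eqref{e y} that
$$\sqrt{2n}-2K\le\|(y')^*\delta_e\|=\|y'\delta_e\|\le2K.$$
Therefore $K\ge\frac14\sqrt{2n}$.
\end{proof}

\section{Close C$^*$-algebras which are not isomorphic}\label{s5}

We pass from derivations to isomorphisms. All the algebras $E_t$ act diagonally on the separable Hilbert space $\ell^2(\mathbb N)\otimes H\otimes H$.

\begin{theorem}\label{t KK}
For $0<t\le\frac12$, the separable unital exact C$^*$-algebras $E_0$ and $E_t$ have the following properties:
\begin{enumerate}[$(a)$]
\item $d(E_0,E_t)\le16t$, and there is a unital linear bijection $\Theta:E_0\to E_t$ with $\|\Theta\|_{cb},\|\Theta^{-1}\|_{cb}\le1+8t$;
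\item there is no Jordan $^*$-isomorphism from $E_0$ onto $E_t$. In particular, these algebras are neither $^*$-isomorphic nor linearly isometric.
\end{enumerate}
\end{theorem}

The obstruction is that $A_0$ lies in a nuclear subalgebra of $\mathcal B$, whereas $A_t$ does not do so even approximately. Put $u_j=\lambda(s_j)\otimes\pi_t(s_j)\in A_t$.

\begin{lemma}\label{l nuclear}
For every nuclear C$^*$-subalgebra $\mathcal F\subseteq\mathcal B$ and every $n$,
$$\max_{j\le n}\dist(u_j,\mathcal F)\ge\frac t2-\frac1{\sqrt n}.$$
\end{lemma}

\begin{proof}
Suppose that $v_j\in\mathcal F$ and $\|u_j-v_j\|\le\eta$ for $j\le n$. The algebra $C^*(r(G))\otimes1$ commutes with $\mathcal F$. By nuclearity,
$$\Big\|\sum_{j\le n}v_j(r(s_j)\otimes1)\Big\|\le\Big\|\sum_{j\le n}v_j\otimes r(s_j)\Big\|_{\min}\le\Big\|\sum_{j\le n}u_j\otimes r(s_j)\Big\|_{\min}+n\eta.$$
By Fell's principle, the last norm equals $\|\sum_{j\le n}r(s_j)\|$, which is at most $2\sqrt n$ \cite{AO}. On the other hand, $\lambda(s_j)r(s_j)\delta_e=\delta_e$. So the vector state at $\delta_e\otimes\delta_e$ takes the value $t$ at each $u_j(r(s_j)\otimes1)$. Hence $nt-n\eta\le2\sqrt n+n\eta$.
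\end{proof}

\begin{proof}[Proof of Theorem \ref{t KK}]
$(a)$ For $b\in E_0$ with $b_\infty=\rho_0(a)$, put
$$\Theta(b)_k=b_k+\rho_t(a)-\rho_0(a).$$
The inverse of $\Theta$ is given by the same formula with $0$ and $t$ interchanged. By \eqref{e close}, each of $\Theta$ and $\Theta^{-1}$ is within $8t$ of the inclusion map in the completely bounded norm. Dividing these maps by $1+8t$ gives the estimate for $d(E_0,E_t)$.\smallskip

$(b)$ Suppose that $\theta:E_0\to E_t$ is a Jordan $^*$-isomorphism. Since $\mathcal B$ has trivial centre, the minimal central projections of either algebra are the coordinate projections, and $\theta$ permutes them. Thus there are a permutation $\sigma$ of $\mathbb N$ and Jordan $^*$-automorphisms $\theta_k$ of $\mathcal B$ such that
$$\theta(b)_{\sigma(k)}=\theta_k(b_k)\qquad(b\in E_0,\ k\in\mathbb N).$$
By I.N. Herstein's theorem \cite{Her}, a Jordan homomorphism onto a prime complex algebra is multiplicative or anti-multiplicative. Hence each $\theta_k(\mathcal N)$ is a nuclear C$^*$-subalgebra of $\mathcal B$.

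Fix $j$, and choose $b\in E_0$ such that $\theta(b)$ is the constant sequence $u_j$. Then $u_j=\theta_k(b_k)$ for every $k$. Since $b_\infty\in A_0\subseteq\mathcal N$,
$$\dist(u_j,\theta_k(\mathcal N))\le\|b_k-b_\infty\|\longrightarrow0\qquad(k\to\infty).$$
This holds for every $j$, which contradicts Lemma \ref{l nuclear} when $n>4/t^2$.

The assertion about isometries follows from Kadison's theorem that linearly isometric unital C$^*$-algebras are Jordan $^*$-isomorphic \cite{Kad51}.
\end{proof}

The algebra $E_0$ is neither nuclear nor simple, and by Theorem \ref{t main} no unital simple algebra can replace it in Theorem \ref{t counter}. Our arguments do not decide whether $\Der(A)$ is hyperreflexive for every separable nuclear $A$, nor whether the algebras in Theorem \ref{t KK} can be chosen simple.

\begin{thebibliography}{99}

\bibitem{AO} C.A. Akemann, P.A. Ostrand, Computing norms in group C$^*$-algebras, \emph{Amer. J. Math.} 98 (1976).

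\bibitem{AEV} J. Alaminos, J. Extremera, A.R. Villena, Hyperreflexivity of the derivation space of some group algebras, \emph{Math. Z.} 266 (2010).

\bibitem{Arv} W. Arveson, Interpolation problems in nest algebras, \emph{J. Funct. Anal.} 20 (1975).

\bibitem{EPR} A. Ben Ali Essaleh, A.M. Peralta, M.I. Ram\'{\i}rez, Weak-local derivations and homomorphisms on C$^*$-algebras, \emph{Linear Multilinear Algebra} 64 (2016); preprint, 2014.

\bibitem{BO} N.P. Brown, N. Ozawa, \emph{C$^*$-algebras and Finite-Dimensional Approximations}, Amer. Math. Soc., 2008.

\bibitem{BOT} M. Burger, N. Ozawa, A. Thom, On Ulam stability, \emph{Israel J. Math.} 193 (2013).

\bibitem{CC} M.D. Choi, E. Christensen, Completely order isomorphic and close C$^*$-algebras need not be $^*$-isomorphic, \emph{Bull. London Math. Soc.} 15 (1983).

\bibitem{CSSWW} E. Christensen, A.M. Sinclair, R.R. Smith, S.A. White, W. Winter, Perturbations of nuclear C$^*$-algebras, \emph{Acta Math.} 208 (2012).

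\bibitem{Her} I.N. Herstein, Jordan homomorphisms, \emph{Trans. Amer. Math. Soc.} 81 (1956).

\bibitem{John82} B.E. Johnson, A counterexample in the perturbation theory of C$^*$-algebras, \emph{Canad. Math. Bull.} 25 (1982).

\bibitem{John96} B.E. Johnson, Symmetric amenability and the nonexistence of Lie and Jordan derivations, \emph{Math. Proc. Cambridge Philos. Soc.} 120 (1996).

\bibitem{John01} B.E. Johnson, Local derivations on C$^*$-algebras are derivations, \emph{Trans. Amer. Math. Soc.} 353 (2001).

\bibitem{Kad51} R.V. Kadison, Isometries of operator algebras, \emph{Ann. of Math.} 54 (1951).

\bibitem{Kad90} R.V. Kadison, Local derivations, \emph{J. Algebra} 130 (1990).

\bibitem{KK} R.V. Kadison, D. Kastler, Perturbations of von Neumann algebras I. Stability of type, \emph{Amer. J. Math.} 94 (1972).

\bibitem{Kis} A. Kishimoto, Dissipations and derivations, \emph{Comm. Math. Phys.} 47 (1976).

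\bibitem{Lar} D.R. Larson, Reflexivity, algebraic reflexivity and linear interpolation, \emph{Amer. J. Math.} 110 (1988).

\bibitem{Loc} \emph{Local and 2-local rigidity on C$^*$-algebras}, preprint, arXiv:2612.09527.

\bibitem{OAI} OpenAI, Kadison's similarity theorem through uniform derivation estimates, preprint, 2026, github.com/openai/math.

\bibitem{Ped} G.K. Pedersen, \emph{C$^*$-algebras and their Automorphism Groups}, Academic Press, 1979.

\bibitem{Pis} G. Pisier, \emph{Similarity Problems and Completely Bounded Maps}, 2nd ed., Lecture Notes in Math. 1618, Springer, 2001.

\bibitem{PS} T. Pytlik, R. Szwarc, An analytic family of uniformly bounded representations of free groups, \emph{Acta Math.} 157 (1986).

\bibitem{RR} \'E. Ricard, J. Roydor, A noncommutative Amir--Cambern theorem for von Neumann algebras and nuclear C$^*$-algebras, \emph{J. Funct. Anal.} 267 (2014).

\bibitem{Sak} S. Sakai, \emph{C$^*$-algebras and W$^*$-algebras}, Springer, 1971.

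\bibitem{SS} E. Samei, J. Soltani Farsani, Hyperreflexivity of bounded $n$-cocycle spaces of Banach algebras, \emph{Monatsh. Math.} 175 (2014).

\bibitem{Shu} V.S. Shul'man, Operators preserving ideals in C$^*$-algebras, \emph{Studia Math.} 109 (1994).

\bibitem{Val} A. Valette, Cocycles d'arbres et repr\'esentations uniform\'ement born\'ees, \emph{C. R. Acad. Sci. Paris S\'er. I} 310 (1990).

\end{thebibliography}

\end{document}
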